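\documentclass[aps,prb,onecolumn,notitlepage,amsmath,amssymb]{revtex4}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newenvironment{proof}{\par\noindent{\em Proof.}\ }{\hfill$\square$\par\medskip}

\begin{document}

\title{Correlated Chains in a Half--Space: From First Passage to the Fractional Meander}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
An ideal chain anchored to a repulsive plane has surface exponent $\gamma_1=1/2$ and an end--point density that vanishes linearly at the plane. I solve the corresponding scaling problem for the non--Markovian Gaussian chain with any size exponent $H\in(0,1)$, that is, for fractional Brownian motion. An absorbing wall, a wall acting on discrete beads and a $\delta$--function potential are proved to give the same limit for the whole path, up to reflection in the last case. The limit is an explicitly reweighted first--passage path. This settles the existence of the fractional Brownian meander. It also proves the prediction of Zoia, Rosso and Majumdar that the end--point density vanishes as $z^{(1-H)/H}$, and gives the amplitude of the partition function.
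\end{abstract}

\maketitle

\section{Introduction}

A long chain attached to a wall forgets most of what happens near the point of attachment. For an ideal chain this can be checked by calculation. Slutsky~\cite{slutsky} did so with images, with lattice walks, and by summing the path integral for a potential $g\,\delta(z)$ to all orders in $g$. The last method gives, for a chain of length $N$ and any $g>0$,
\begin{equation}\label{eq:slutsky}
\mathcal Z(g,N)\sim\sqrt{\frac{2}{\pi}}\,\frac{N^{-1/2}}{g},
\qquad
G(z,N)\simeq\frac{|z|}{2N}\,e^{-z^2/2N},
\end{equation}
for the partition function and the end--point density. Up to the choice of side, the density is the one found at an absorbing wall.

All three calculations need independent steps. The simplest model without them is fractional Brownian motion, a Gaussian chain of size $N^H$ which is swollen for $H>1/2$ and compact for $H<1/2$. It has no diffusion equation and no reflection principle. Its survival probability at a wall has recently been determined sharply~\cite{monch26,hn}. To my knowledge the shape of the surviving chain has remained open, and it was not even known that this shape has a limit~\cite{abk}.

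In this paper we find the limit for every $H$. We first define the models, state the result and compare it with earlier work. We then treat impenetrable walls, by showing that widely separated scales decouple and using time reversal to identify the limit. Finally we evaluate the path integral with the $\delta$--potential, without expanding in $g$.

\section{Chains, walls and meanders}

\subsection{The chain}\label{sec:chain}

The coordinates parallel to the wall are independent of the normal one, so we keep only the latter. It is the continuous centered Gaussian process $(B_t)_{t\in\mathbb R}$ with $B_0=0$ and $\E(B_t-B_s)^2=|t-s|^{2H}$. Its law is unchanged by the scaling $B_t\to cB_{t/c^{1/H}}$, the reflection $B\to-B$, the shift $B_t\to B_{b+t}-B_b$, and the reversal $B_t\to B_b-B_{b-t}$. Put
\begin{equation}
\phi=\frac{1-H}{H},\qquad \beta=\min(H,1-H),\qquad
M=\max_{0\le t\le1}B_t,\qquad \Pi(\eps)=\Pb(M\le\eps).
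\end{equation}
We write $\|\cdot\|$ for the maximum norm on $C[0,1]$. The constants $c,C>0$ depend only on $H$ and on exponents that have been fixed. The following published facts will be used.
\begin{enumerate}
\item Almost surely finite suprema of Gaussian processes have Gaussian tails, with the Borell--TIS concentration bound. The support of $B$ consists of all continuous paths starting at $0$. The function $\ln\Pi$ is concave on $(0,\infty)$~\cite{bogachev}.
\item Molchan's theorem~\cite{molchan} states that
\begin{equation}\label{eq:molchan}
\Pi(\eps)=\eps^{\phi+o(1)},\qquad\eps\to0 .
\end{equation}
With the previous item, it shows that $M$ has a density $p$. We take $p$ to be the right derivative of $\Pi$.
\item With $\mathcal F_s=\sigma(B_u:u\le s)$, one has ${\rm Var}(B_t\mid\mathcal F_s)\ge c(t-s)^{2H}$ for $0\le s<t$~\cite{mvn}.
\item The local time $L([s,t],x)=\int_s^t\delta(B_u-x)\,du$ exists and is jointly continuous. The measure $L(dt,x)$ is carried by $\{t:B_t=x\}$, and $\int f(t,B_t)\,dt=\int dx\int f(t,x)L(dt,x)$ for Borel $f\ge0$~\cite{berman,gh}.
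\end{enumerate}

\subsection{Three walls and one limit}

We compare three ways of anchoring the chain. In each case lengths are rescaled so that the path lies in $C[0,1]$.

{\em The absorbing wall.} Let $\mu_\eps$ be the law of $\eps+B$ conditioned to be nonnegative on $[0,1]$. The conditioning event has probability $\Pi(\eps)$. A chain of length $N$ anchored at unit distance corresponds to $\eps=N^{-H}$.

{\em The chain of beads.} Fix $x_0\in\mathbb R$, require $x_0+B_k\ge0$ only for $k=1,\dots,N$, and consider $N^{-H}(x_0+B_{Ns})$, $0\le s\le1$.

{\em The $\delta$--wall.} Weight the path by $e^{-gL([0,N],0)}$, as in Ref.~\cite{slutsky}, and consider $N^{-H}B_{Ns}$. By scaling, the partition function relative to the free chain is
\begin{equation}
\mathcal Z(g,N)=\E\,e^{-\hat gL([0,1],0)},\qquad \hat g=gN^{1-H}.
\end{equation}

To describe the limit, run a {\em free} chain until it first passes level one, at $T=\inf\{t>0:B_t>1\}$. Read it backwards and rescale it to unit length:
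\begin{equation}
Y_s=T^{-H}\bigl(1-B_{T(1-s)}\bigr),\qquad 0\le s\le1 .
\end{equation}
This path starts at $0$, is nonnegative, and ends at $T^{-H}$. Since $\{T\ge t\}=\{\max_{[0,t]}B\le1\}$, scaling shows that $T^{-H}$ has the law of $M$. The {\em fractional meander} is the probability law defined by
\begin{equation}\label{eq:meander}
\m(F)=\frac{\E\bigl[T^{-H}F(Y)\bigr]}{\E M}.
\end{equation}
We measure convergence in the Kantorovich distance $d(\mu,\nu)=\sup_F|\mu(F)-\nu(F)|$, where $F$ ranges over functionals that are $1$--Lipschitz for $\|\cdot\|$. This distance is complete on laws with a finite first moment, and convergence in it implies weak convergence.

\begin{theorem}\label{thm}
Let $0<H<1$ and $0<a<\min(1,\phi)$.

(i) At the absorbing wall, $d(\mu_\eps,\m)\le C\eps^a$ for $0<\eps\le1$.

(ii) The end point of the meander has the density
\begin{equation}\label{eq:G}
G(z)=\frac{z\,p(z)}{\E M},\qquad z>0 .
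\end{equation}
The limit $C_H=\lim_{\eps\to0}\eps^{-\phi}\Pi(\eps)$ is finite and positive, and
\begin{equation}\label{eq:zrm}
G(z)=\frac{\phi\,C_H}{\E M}\;z^{(1-H)/H}\bigl(1+O(z^a)\bigr),\qquad z\to0 .
\end{equation}

(iii) For every $x_0$, the chain of beads converges weakly to $\m$ as $N\to\infty$.

(iv) At the $\delta$--wall, as $\hat g\to\infty$,
\begin{equation}\label{eq:Z}
\mathcal Z(g,N)\sim 2H\,\E M\;\frac{N^{H-1}}{g},
\end{equation}
and the chain converges weakly to the meander multiplied by an independent fair sign. In particular, its end point has the limiting density $G(|z|)/2$.
\end{theorem}

In the convention $\mathcal Z\propto N^{\gamma_1-1}$, Eq.~(\ref{eq:Z}) gives $\gamma_1=H$. For $H=1/2$ we have $p(z)=\sqrt{2/\pi}\,e^{-z^2/2}$ and $\E M=\sqrt{2/\pi}$, and both formulas in (\ref{eq:slutsky}) are recovered. For $H\le1/2$ the rate in (i) is optimal up to an arbitrarily small power, because the starting points alone differ by $\eps$.

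\subsection{A short account of earlier work}

For $H=1/2$, part (i) without a rate is due to Durrett, Iglehart and Miller~\cite{dim}. In that case Eq.~(\ref{eq:meander}) is a combination of classical Brownian identities~\cite{williams,imhof,bly}.

For general $H$, Zoia, Rosso and Majumdar~\cite{zrm} predicted the exponent in Eq.~(\ref{eq:zrm}) from a scaling argument. Wiese, Majumdar and Rosso~\cite{wmr} confirmed it to first order in $H-1/2$, and Delorme and Wiese~\cite{dw} computed $p$ to the same order. Arutkin, Walter and Wiese~\cite{aww} argued on physical grounds that the end point, the first--passage time and the maximum share one scaling function. Equation~(\ref{eq:G}) should therefore be read as the proof of an anticipated relation.

Aurzada, Buck and Kilian~\cite{abk} posed the convergence of $\mu_\eps$ as an open problem. They solved a penalized version of it, whose limit does not stay on one side of the wall. M\"onch~\cite{monch18} proved that $\Pb(L([0,N],0)\le1)\sim cN^{H-1}$, which already implies $\gamma_1=H$. The additions in part (iv) are the limit law and the value $c=2H\,\E M$, which follows from Eq.~(\ref{eq:Z}) by Karamata's theorem.

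The closest results are two preprints of 2026. M\"onch~\cite{monch26} proved that $C_H$ exists for $H<1/2$, and described the microscopic neighborhood of the maximum in that range. Hashorva and Novikov~\cite{hn} proved $\Pi(\eps)=C_H\eps^\phi(1+O(\eps^{\min(1,\phi)}))$ for all $H$. The existence of $C_H$ is thus not new, and their error term for $\Pi$ is slightly better than the one that follows from our argument. The main theorems of these papers do not describe the conditioned path on the scale of the whole chain, and the proofs below do not rely on them.

Several of our tools have precedents. Combining time reversal with a variation of the chain length goes back to Molchan~\cite{molchan}, and is also used in Refs.~\cite{abk,hn}. Hashorva and Novikov proved and exploited the nonnegativity of the covariance form conjugated by a power of time. Lemma~\ref{lem:matrix} is a coercive variant of their inequality. We insert it in the Helffer--Sj\"ostrand formula~\cite{hs}, following the weighted--estimate method of Combes and Thomas~\cite{ct}.

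\subsection{Time reversal}

The meander will arise twice from the same integral. For $y>0$ let $T_y=\inf\{t>0:B_t>y\}$. For a bounded continuous $F$ on $C[0,1]$, define
\begin{equation}\label{eq:J}
J_{b,\delta}(F)=\int_0^\infty dy\;\E\Bigl[\one\{b-\delta\le T_y<b\}\,F\bigl(s\mapsto y-B_{\tau-s}\bigr)\Bigr].
\end{equation}
Here $b$ is either $1$ or $1+\delta$, and $\tau$ is either $1$ or $T_y$.

\begin{lemma}\label{lem:reversal}
For each of these choices, $J_{b,\delta}(F)/\delta\to H\,\E M\;\m(F)$ as $\delta\to0$.
\end{lemma}

\begin{proof}
For each $y$, replace $B_t$ by $yB_{t/y^{1/H}}$. This turns $T_y$ into $u=y^{1/H}T$. Using $u$ as the integration variable, with $dy=Hu^{H-1}T^{-H}du$, gives
\begin{equation}
J_{b,\delta}(F)=H\int_{b-\delta}^b du\,u^{H-1}\,
\E\Bigl[T^{-H}F\Bigl(s\mapsto (u/T)^H\bigl(1-B_{T(\tau-s)/u}\bigr)\Bigr)\Bigr],
\end{equation}
where now $\tau$ is $1$ or $u$. As $u\to1$, the path inside $F$ tends uniformly to $Y$. Since $\E T^{-H}=\E M<\infty$, dominated convergence applies.
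\end{proof}

\section{Results for impenetrable walls}

\subsection{Decoupling of scales}

In logarithmic time the chain is stationary: $\E B_tB_{t'}=(tt')^Hr(\ln(t/t'))$ for $t,t'>0$, where $r$ is even and
\begin{equation}\label{eq:r}
2r(u)=e^{Hu}+e^{-Hu}-e^{Hu}(1-e^{-u})^{2H}=O(e^{-\beta u}),\qquad u\ge0 .
\end{equation}
The spectral density $S(z)=\int r(u)e^{-izu}du$ is therefore analytic for $|{\rm Im}\,z|<\beta$. We recall how its known form is obtained. The Laplace transform of $2r$ is
\[
\frac1{s-H}+\frac1{s+H}-\frac{\Gamma(2H+1)\Gamma(s-H)}{\Gamma(s+H+1)},
\]
first for ${\rm Re}\,s>H$ and then by continuation. Adding the values at $s=\pm iz$ and using Euler's reflection formula, we find
\begin{equation}\label{eq:S}
S(z)=\frac{\Gamma(2H+1)\sin\pi H}{\pi}\,\cosh(\pi z)\,\Gamma(iz-H)\Gamma(-iz-H)
=S(0)\prod_{n=0}^\infty\frac{1+z^2/(n+\frac12)^2}{1+z^2/(n-H)^2}.
\end{equation}
For real $\lambda$, $S(\lambda)$ is positive, and by Stirling's formula it is comparable to $(1+|\lambda|)^{-1-2H}$.

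Fix $0<\kappa<\beta$ and times $0<t_1<\dots<t_n\le1$. Let $\Sigma$ be the covariance matrix of $(B_{t_i})$, and put
\begin{equation}
Q=\Sigma^{-1},\qquad W={\rm diag}(t_i^\kappa),\qquad R=WQW^{-1}.
\end{equation}
The norms $|x|_\Sigma=\langle x,\Sigma x\rangle^{1/2}$ and $|x|_Q=\langle x,Qx\rangle^{1/2}$ are dual to each other. No constant below depends on $n$ or on the times.

\begin{lemma}\label{lem:matrix}
For all $u,u'\in\mathbb R^n$,
\begin{equation}\label{eq:coercive}
\langle u,Ru\rangle\ge c|u|_Q^2,\qquad |\langle u,Ru'\rangle|\le C|u|_Q|u'|_Q .
\end{equation}
Moreover, if $k_i=t_i^He^{-b|\ln t_i-u_0|}$ with $b>0$ and $u_0\in\mathbb R$, then $|k|_Q\le C_b$, where $C_b$ depends only on $b$ and $H$.
\end{lemma}

\begin{proof}
We first show that, for real $\lambda$,
\begin{equation}\label{eq:sector}
{\rm Re}\,S(\lambda+i\kappa)\ge cS(\lambda),\qquad |S(\lambda+i\kappa)|\le CS(\lambda).
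\end{equation}
Stirling's formula gives $S(\lambda+i\kappa)/S(\lambda)\to1$ as $|\lambda|\to\infty$. By continuity and conjugation symmetry, it is then enough to prove ${\rm Re}\,S(z)>0$ for $z=\lambda+i\kappa$ with $\lambda\ge0$.

For $q\ge\beta$ put $\alpha(q)=\arg(q^2+z^2)$. This lies in $[0,\pi/2)$, is nonincreasing in $q$, and is $O(q^{-2})$. In increasing order, the numbers $|n-H|$ are $q_0=\beta$, $q_1=1-\beta$, and $q_n=n-H$ for $n\ge2$. By Eq.~(\ref{eq:S}), $S(z)=|S(z)|e^{-i\Theta}$ with $S(z)\ne0$ and
\[
\Theta=\sum_{n\ge0}\bigl[\alpha(q_n)-\alpha(n+\tfrac12)\bigr].
\]
Since $q_n\le n+\frac12$, we have $\Theta\ge0$. On the other hand, $q_1\ge\frac12$, and $q_n\ge n-\frac32$ for $n\ge3$. Pairing the terms in this second way, and using $q_2\ge1+\beta\ge3\beta$, gives
\[
\Theta\le\alpha(q_0)+\alpha(q_2)\le\alpha(\beta)+\alpha(3\beta).
\]
The last sum is less than $\pi/2$, because
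\[
{\rm Re}\bigl[(\beta^2+z^2)(9\beta^2+z^2)\bigr]
=(\lambda^2+\beta^2-\kappa^2)(\lambda^2+9\beta^2-\kappa^2)-4\kappa^2\lambda^2>0 .
\]
This proves (\ref{eq:sector}).

Now write $\hat x(\lambda)=\sum_jx_jt_j^{H+i\lambda}$. Fourier inversion gives
\begin{equation}
|x|_\Sigma^2=\int\frac{d\lambda}{2\pi}S(\lambda)|\hat x|^2,\qquad
\langle x,W\Sigma W^{-1}y\rangle=\int\frac{d\lambda}{2\pi}S(\lambda+i\kappa)\,\hat x\,\overline{\hat y}.
\end{equation}
By (\ref{eq:sector}), the matrix $P=\Sigma^{-1/2}W\Sigma W^{-1}\Sigma^{-1/2}$ satisfies $\langle v,Pv\rangle\ge c|v|^2$ and has operator norm at most $C$. Hence $P^{-1}$ has norm at most $1/c$, and
$\langle v,P^{-1}v\rangle\ge c|P^{-1}v|^2\ge(c/C^2)|v|^2$.
Since $P^{-1}=\Sigma^{1/2}R\Sigma^{1/2}$, these are the bounds (\ref{eq:coercive}).

Finally, the Fourier transform of $e^{-b|u-u_0|}$ has modulus $2b/(b^2+\lambda^2)$. The Cauchy--Schwarz inequality gives
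\[
\langle x,k\rangle^2\le|x|_\Sigma^2\int\frac{d\lambda}{2\pi}\frac{4b^2}{(b^2+\lambda^2)^2S(\lambda)} .
\]
The integral converges because $H<1$, and duality gives the bound on $|k|_Q$.
\end{proof}

The next lemma shows that this estimate survives any convex potential acting on individual points of the chain.

\begin{lemma}\label{lem:cov}
Let $X\in\mathbb R^n$ have density proportional to $e^{-U}$, where
\[
U(X)=\tfrac12\langle X-m,Q(X-m)\rangle+\sum_iV_i(X_i),
\]
$m\in\mathbb R^n$, and the $V_i$ are smooth and convex with bounded second derivatives. For Lipschitz $f$ and $h\in\mathbb R^n$,
\begin{equation}
\bigl|{\rm Cov}\bigl(f(X),\langle Qh,X\rangle\bigr)\bigr|\le C\,|Wh|_Q\;\mathop{\rm ess\,sup}|W^{-1}\nabla f|_\Sigma ,
\end{equation}
with $C$ independent of $m$ and of the $V_i$.
\end{lemma}

\begin{proof}
The Hessian of $U$ is $Q+D(X)$, where $D$ is diagonal, bounded and nonnegative. The Helffer--Sj\"ostrand formula~\cite{hs} states that the covariance equals $\E\langle\nabla f,u\rangle$. Here $u$ is the vector field in the Sobolev space $H^1(e^{-U};\mathbb R^n)$ that satisfies
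\begin{equation}
\sum_i\E[\nabla v_i\cdot\nabla u_i]+\E\langle v,(Q+D)u\rangle=\E\langle v,Qh\rangle
\end{equation}
for all $v$ in that space. Choose $v=W^2u$. Because $W$ is diagonal, the gradient term and the term with $D$ are nonnegative. Thus
\[
\E\langle Wu,RWu\rangle\le\E\langle Wu,RWh\rangle ,
\]
and (\ref{eq:coercive}) yields $(\E|Wu|_Q^2)^{1/2}\le C|Wh|_Q$. It remains to note that $|\langle\nabla f,u\rangle|\le|W^{-1}\nabla f|_\Sigma|Wu|_Q$.
\end{proof}

\subsection{Moving the anchor}

Let $0<\delta\le1$, and let the wall act on a nonempty closed set of times $A\subset[\delta,1]$. For real $x,v$ put
\begin{equation}
K_A(x,v)=\{x+vt+B_t\ge0\ \text{for all }t\in A\},\qquad \Lambda(x,v)=\ln\Pb(K_A(x,v)).
\end{equation}
These events have positive probability by the support property. Let $\mu_{A,x}$ be the law of $x+B$ on $[0,1]$ given $K_A(x,0)$.

\begin{lemma}\label{lem:anchor}
Uniformly in $A$, $\delta$, $x$, $x'$ and $v$,
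\begin{align}
d(\mu_{A,x},\mu_{A,x'})&\le C\delta^{\kappa-H}|x-x'|,\label{eq:anchor}\\
|\Lambda(x,v)-\Lambda(x',v)-\Lambda(x,0)+\Lambda(x',0)|&\le C\delta^{\kappa-H}|x-x'|\,|v|.\label{eq:mixed}
\end{align}
\end{lemma}

The gain is the factor $\delta^\kappa$. Moving the anchor by the natural length $\delta^H$ changes the law of the chain by only $O(\delta^\kappa)$.

\begin{proof}
Let $h(t)=\min(1,t/\delta)^{2(H-\kappa)}$, so that $h=1$ on $A$. On $(0,1]$ we have
\[
t^\kappa h(t)=\delta^{\kappa-H}\,t^He^{-(H-\kappa)|\ln(t/\delta)|},\qquad
t^{1-\kappa}=t^He^{-(1-H-\kappa)|\ln t|}.
\]
Take a finite grid with $t_n=1$, and write $h=(h(t_i))$ and ${\bf t}=(t_i)$. Lemma~\ref{lem:matrix} gives
\begin{equation}\label{eq:norms}
|Wh|_Q\le C\delta^{\kappa-H},\qquad |W^{-1}{\bf t}|_Q\le C .
\end{equation}

Choose a smooth convex function $\vartheta$ with bounded second derivative, zero on $[0,\infty)$ and positive elsewhere. Put $V_i=k\vartheta$ if $t_i\in A$ and $V_i=0$ otherwise. Weight the vector $X_i=B_{t_i}+xh(t_i)+vt_i$ by $e^{-\sum V_i(X_i)}$, and call the mean weight $Z(x,v)$. The weighted law is that of Lemma~\ref{lem:cov} with $m=xh+v{\bf t}$. Differentiating the Gaussian factor gives
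\begin{equation}
\partial_x\E f(X)={\rm Cov}\bigl(f,\langle Qh,X\rangle\bigr),\qquad
\partial_x\partial_v\ln Z={\rm Cov}\bigl(\langle Q{\bf t},X\rangle,\langle Qh,X\rangle\bigr)-\langle{\bf t},Qh\rangle .
\end{equation}

Let $f(X)$ be a $1$--Lipschitz functional $F$ evaluated on the polygon through $(0,0)$ and the points $(t_i,X_i)$. Then $\sum_i|\partial_if|\le1$ almost everywhere, so
\[
|W^{-1}\nabla f|_\Sigma\le\sum_i|\partial_if|\,t_i^{H-\kappa}\le1 .
\]
By Lemma~\ref{lem:cov} and (\ref{eq:norms}), $|\partial_x\E f|\le C\delta^{\kappa-H}$. For the second derivative, Eqs.~(\ref{eq:coercive}) and (\ref{eq:norms}) give
\[
|W^{-1}Q{\bf t}|_\Sigma=|R^{\top}W^{-1}{\bf t}|_\Sigma\le C,\qquad
|\langle{\bf t},Qh\rangle|=|\langle W^{-1}{\bf t},RWh\rangle|\le C\delta^{\kappa-H}.
\]
Hence $|\partial_x\partial_v\ln Z|\le C\delta^{\kappa-H}$.

Integrate these bounds and let $k\to\infty$. Then refine the grid so that it becomes dense both in $[0,1]$ and in $A$. Dominated convergence gives (\ref{eq:mixed}), and gives (\ref{eq:anchor}) for the conditional laws of $B+xh$. Adding the deterministic path $x(1-h)$ contributes at most $|x-x'|$ to the distance, which is absorbed in $C$.
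\end{proof}

\subsection{The limit at the absorbing wall}\label{sec:limit}

We now prove part (i) of the theorem; it suffices to consider small $\eps$. Since $\beta/H=\min(1,\phi)$, we can choose $\kappa<\beta$ and $\eta>0$ with $\kappa/H\ge a+2\eta$ and $\eta<aH$. Set
\begin{equation}\label{eq:delta}
\delta=\eps^{(1+\eta)/H},\qquad\text{so that}\qquad \eps\,\delta^{\kappa-H}\le\eps^{a+\eta}.
\end{equation}
Call a quantity {\em negligible} if it is $O(\eps^k)$ for every $k$. Since $\delta^H=\eps^{1+\eta}$, the event
\[
\mathcal E=\Bigl\{\max_{[0,\delta]}|B|>\eps/4\Bigr\}
\]
has negligible probability. We abbreviate $K_{\delta,x}=K_{[\delta,1]}(x,0)$ and $\mu_{\delta,x}=\mu_{[\delta,1],x}$. The event $K_{0,x}$ is defined in the same way, with the wall acting on all of $[0,1]$.

{\em Existence.} For $\eps/2\le x\le\eps$ we have $K_{0,x}\subset K_{\delta,x}\subset K_{0,x}\cup\mathcal E$. By (\ref{eq:molchan}), $\Pb(K_{0,x})=\Pi(x)$ is at least a fixed power of $\eps$. The Cauchy--Schwarz inequality and $\E\|B\|^2<\infty$ then show that $d(\mu_x,\mu_{\delta,x})$ is negligible. Together with (\ref{eq:anchor}) and (\ref{eq:delta}), this gives
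\[
d(\mu_x,\mu_\eps)\le C\eps^a,\qquad \eps/2\le x\le\eps .
\]
Summing over dyadic scales, we see that $\mu_\eps$ converges to some law $\mu_*$. Using (\ref{eq:anchor}) once more,
\begin{equation}\label{eq:close}
d(\mu_x,\mu_*)\le C\eps^a\quad(0<x\le\eps),\qquad
d(\mu_{\delta,x},\mu_*)\le C\eps^a\quad(|x|\le\eps).
\end{equation}

{\em Identification.} Let $F$ be bounded and $1$--Lipschitz. Integrate over all starting heights the chains that cross the wall before time $\delta$ but not afterwards:
\begin{equation}
I_\delta(F)=\int_{\mathbb R}dx\;\E\bigl[(\one_{K_{\delta,x}}-\one_{K_{0,x}})F(x+B)\bigr].
\end{equation}
We evaluate this in two ways. First put $B'_t=B_1-B_{1-t}$ and $y=x+B_1$, so that $x+B_s=y-B'_{1-s}$. Both events are empty for $y<0$. For $y>0$ they say that $B'$ does not exceed $y$ up to time $1-\delta$ and up to time $1$, respectively. Thus $I_\delta(F)=J_{1,\delta}(F)$ with $\tau=1$, and Lemma~\ref{lem:reversal} gives
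\begin{equation}\label{eq:first}
\delta^{-1}\bigl[I_\delta(F)-\mu_*(F)I_\delta(1)\bigr]\to H\,\E M\,\bigl[\m(F)-\mu_*(F)\bigr].
\end{equation}

For the second evaluation, note that on $K_{\delta,x}\setminus K_{0,x}$ the path $x+B$ has a zero in $[0,\delta]$. This forces $|x|\le\max_{[0,\delta]}|B|$, so the range $|x|>\eps$ makes a negligible contribution. For $|x|\le\eps$, the integrand of $I_\delta(F)-\mu_*(F)I_\delta(1)$ is
\[
\Pb(K_{\delta,x})\bigl[\mu_{\delta,x}(F)-\mu_*(F)\bigr]-\Pb(K_{0,x})\bigl[\mu_x(F)-\mu_*(F)\bigr],
\]
where the last term is absent for $x\le0$. Both probabilities are at most $\Pi(\eps)+\Pb(\mathcal E)=\eps^{\phi+o(1)}$. By (\ref{eq:close}) and $1+\phi=1/H$,
\begin{equation}
|I_\delta(F)-\mu_*(F)I_\delta(1)|\le\eps^{a+1/H+o(1)}=o(\delta),
\end{equation}
because $a>\eta/H$. Comparison with (\ref{eq:first}) gives $\mu_*=\m$, which proves (i).

\subsection{The density near the wall}

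Equation~(\ref{eq:G}) follows at once from (\ref{eq:meander}), since $Y_1=T^{-H}$ has the law of $M$. To obtain (\ref{eq:zrm}) we need the behavior of $p$ near zero. We compare the chain with an infinite chain that has a drift,
\begin{equation}
\Psi(x,v)=\Pb(x+vt+B_t\ge0\ \text{for all }t\ge0),
\end{equation}
for which scaling gives the exact relation $\Psi(x,v)=\Psi(\theta x,\theta^{-\phi}v)$, $\theta>0$.

Keep $\delta$ as in (\ref{eq:delta}) and take $A=[\delta,1]$. Suppose that $\eps/4\le x\le2\eps$ and $v\ge\eps^{-\eta}$. The constraint on $[0,\delta]$ can then fail only on $\mathcal E$. The constraint on $[1,\infty)$ can fail only if $\sup_{t\ge1}|B_t|/t>\eps^{-\eta}$, which also has negligible probability. All the survival probabilities involved are at least $\Pi(\eps/4)$. Therefore
\begin{equation}\label{eq:compare}
\Lambda(x,v)-\ln\Psi(x,v)\quad\text{and}\quad\Lambda(x,0)-\ln\Pi(x)\quad\text{are negligible,}
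\end{equation}
uniformly in this range.

For $|\rho|\le1/2$ define $\Delta_\rho(x)=\ln\Pi((1+\rho)x)-\ln\Pi(x)$. Let $1/2\le\theta\le1$ and $v=\theta^{-\phi}\eps^{-\eta}$. Equations~(\ref{eq:mixed}), (\ref{eq:delta}) and (\ref{eq:compare}) give
\[
\Delta_\rho(\theta\eps)=\ln\frac{\Psi((1+\rho)\theta\eps,\,\theta^{-\phi}\eps^{-\eta})}{\Psi(\theta\eps,\,\theta^{-\phi}\eps^{-\eta})}+O(|\rho|\eps^a+\eps^2),
\]
uniformly in $\rho$ and $\theta$. The ratio does not depend on $\theta$. Summing over dyadic scales, we conclude that $\Delta_\rho(\eps)$ has a limit as $\eps\to0$, and lies within $O(|\rho|\eps^a+\eps^2)$ of it. Telescoping along a geometric sequence and using (\ref{eq:molchan}) identifies the limit as $\phi\ln(1+\rho)$.

Concavity of $\ln\Pi$ gives, for $\rho>0$,
\[
\frac{\Delta_\rho(\eps)}{\rho}\le\frac{\eps\,p(\eps)}{\Pi(\eps)}\le\frac{\Delta_{-\rho}(\eps)}{-\rho}.
\]
The choice $\rho=\eps$ yields
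\begin{equation}
\frac{\eps\,p(\eps)}{\Pi(\eps)}=\phi+O(\eps^a).
\end{equation}
Integrating, $\Pi(\eps)=C_H\eps^\phi(1+O(\eps^a))$ with $0<C_H<\infty$. Substituting both relations in (\ref{eq:G}) proves (\ref{eq:zrm}) and completes part (ii).

Equation~(\ref{eq:G}) also determines the far tail. The theory of high Gaussian maxima (Ref.~\cite{piterbarg}, Theorem D.3) gives $\Pb(M>z)\sim c\,z^{\max(1,\phi)-2}e^{-z^2/2}$, and hence
\begin{equation}
\int_z^\infty G(y)\,dy\sim c'\,z^{\max(1,\phi)-1}e^{-z^2/2},\qquad z\to\infty .
\end{equation}
The only exponent compatible with $G(z)\propto z^\chi e^{-z^2/2}$ at large $z$ is therefore $\chi=\max(1,\phi)$, which has a corner at $H=1/2$. The perturbative value $\chi=1-2(H-\frac12)$ of Ref.~\cite{wmr} is, to first order, the average of the two branches. It is not the limiting exponent at fixed $H\ne1/2$.

\subsection{The chain of beads}

After rescaling, the chain of beads has the law $\mu_{A,x_0N^{-H}}$ with $A=\{1/N,2/N,\dots,1\}$. Put
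\[
\eps=N^{-H+\kappa/2},\qquad \eps'=N^{-H+\kappa/4}.
\]
Equation~(\ref{eq:anchor}) with $\delta=1/N$ shows that raising the anchor to $\eps$ changes the law by $O(N^{-\kappa/2})$.

The probability that $B$ oscillates by more than $\eps'$ on one of the $N$ bonds is at most $N\,\Pb(2\|B\|>N^{\kappa/4})$, which is negligible. Outside this event, $K_A(\eps,0)$ implies $K_{0,\eps+\eps'}$. Moreover, $K_{0,\eps}\subset K_A(\eps,0)$ always. Part (ii) gives $\Pi(\eps+\eps')/\Pi(\eps)\to1$, so $\Pb(K_{0,\eps}\mid K_A(\eps,0))\to1$. Thus the total variation distance between $\mu_{A,\eps}$ and $\mu_\eps$ tends to zero, and (iii) follows from (i).

\section{Results from the path integral}

\subsection{Visited levels carry local time}

A strong $\delta$--potential suppresses paths with positive local time at the wall. To treat it as impenetrable, we must know that a path cannot reach a typical level without accumulating local time there. For Brownian motion this follows from the Markov property. For general $H$ we prove it directly. The argument is not specific to $[0,1]$: by scaling and shifting, the result holds on every fixed interval.

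\begin{lemma}\label{lem:local}
Almost surely, $L([0,1],x)>0$ for Lebesgue--almost every $x\in B([0,1])$.
\end{lemma}

\begin{proof}
Fix $s\ge0$. Put $\ell_k=2^{-k}$ and $I_k=[s+\ell_k/2,\,s+\ell_k]$, and define
\[
O_k=\ell_k^{-H}\max_{0\le t\le\ell_k}|B_{s+t}-B_s|,\qquad
N_k=\ell_k^{H-2}\int L(I_k,x)^2\,dx .
\]
We show that, for a large constant $C_0$, with probability at least $1-2\cdot8^{-n}$ there is an index $n<k\le2n$ with $O_k\le C_0$ and $N_k\le C_0$.

The sum $\sum_{n<k\le2n}O_k$ has mean at most $Cn$. It is the supremum of the Gaussian variables $\sum_k\pm\ell_k^{-H}(B_{s+t_k}-B_s)$ over signs and over $0\le t_k\le\ell_k$. By (\ref{eq:r}), $|\E B_tB_{t'}|\le Ct^{H-\beta}(t')^{H+\beta}$ for all $t,t'>0$. The terms with indices $j\le k$ therefore have covariance at most $C2^{-\beta(k-j)}$ in absolute value, and every such variable has variance at most $Cn$. For large $C_0$, the Borell--TIS inequality gives $\Pb(\sum O_k>C_0n/2)\le8^{-n}$. Outside this event, fewer than $n/2$ of the $O_k$ exceed $C_0$.

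Next, $\int L(I_k,x)^2dx$ is the limit of $\iint_{I_k^2}\varphi(B_t-B_{t'})\,dt\,dt'$ as the Gaussian density $\varphi$ shrinks to a point. Given $\mathcal F_{s+\ell_k/2}$, the increment $B_t-B_{t'}$ is Gaussian with variance at least $c|t-t'|^{2H}$, by item 3 of Sec.~\ref{sec:chain}. Whatever its conditional mean, the conditional expectation of $\varphi(B_t-B_{t'})$ is at most $C|t-t'|^{-H}$. Fatou's lemma gives $\E[N_k\mid\mathcal F_{s+\ell_k/2}]\le C$.

The intervals $I_k$ have disjoint interiors, so we may condition successively in order of time. Any $j$ prescribed variables $N_k$ all exceed $C_0$ with probability at most $(C/C_0)^j$. Hence the probability that at least $n/2$ of them do so is at most $2^n(C/C_0)^{n/2}$, which is below $8^{-n}$ for large $C_0$. This proves the claim.

By the Borel--Cantelli lemma, almost surely, for all large $n$, such an index exists for every $s\in4^{-n}\mathbb Z\cap[0,1]$. Given $t\in[0,1)$, choose $s$ in this grid with $s\le t<s+4^{-n}$, and take the corresponding $k$. For large $n$ we have $t\in[s,s+\ell_k]\subset[0,1]$. The function $L(I_k,\cdot)$ has integral $\ell_k/2$, so by the Cauchy--Schwarz inequality it is positive on a set of measure at least $\ell_k^H/(4C_0)$. This set lies within distance $2C_0\ell_k^H$ of $B_t$. Consequently $B_t$ is not a density point of $\{x:L([0,1],x)=0\}$. Lebesgue's density theorem finishes the proof.
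\end{proof}

\subsection{Partition function and probability distribution}

For a bounded continuous $F\ge0$ on $C[0,1]$, put
\[
\mathcal Z_{\hat g}(F)=\E\bigl[e^{-\hat gL([0,1],0)}F(B)\bigr],
\]
and write $F^-(w)=F(-w)$. Part (iv) is equivalent to
\begin{equation}\label{eq:goal}
\hat g\,\mathcal Z_{\hat g}(F)\to H\,\E M\,\bigl[\m(F)+\m(F^-)\bigr],\qquad\hat g\to\infty .
\end{equation}

We average over the length of the part of the chain that feels the potential. For $0<\delta<1$ and $b\in\{1,1+\delta\}$, let
\begin{equation}
\mathcal N_{b}=\hat g\int_0^\delta dt\;\E\bigl[e^{-\hat gL([0,b-t],0)}F(B)\bigr].
\end{equation}
Local time increases with the length, so
\begin{equation}\label{eq:sandwich}
\mathcal N_{1+\delta}\le\delta\,\hat g\,\mathcal Z_{\hat g}(F)\le\mathcal N_1 .
\end{equation}
Let $B^{(t)}$ be the shifted path $s\mapsto B_{t+s}-B_t$ on $[0,1]$. Shift invariance, followed by the occupation formula, gives
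\begin{equation}\label{eq:occupation}
\mathcal N_b=\E\int_0^\delta dt\;\hat g\,e^{-\hat gL([t,b],B_t)}F(B^{(t)})
=\E\int dx\int_0^\delta F(B^{(t)})\;\hat g\,e^{-\hat gL([t,b],x)}L(dt,x).
\end{equation}

The inner measure is an exact differential. Regarded as a measure on $[0,b]$, it gives the interval $[0,t]$ the mass
\[
e^{-\hat gL([t,b],x)}-e^{-\hat gL([0,b],x)} .
\]
Its total mass is thus at most one, and it vanishes unless $x\in B([0,b])$. For such $x$, let $\sigma_x$ be the last visit to $x$ in $[0,b]$. Apply Lemma~\ref{lem:local} to all intervals $[q,b]$ with rational $q$. For almost every $x\in B([0,b])$, it shows that $L([t,b],x)$ is positive for $t<\sigma_x$; it is zero for $t\ge\sigma_x$. As $\hat g\to\infty$, the measure therefore converges weakly to the unit mass at $\sigma_x$.

The cases $\sigma_x=0$ and $\sigma_x=\delta$ occur for at most one level each. The length of $B([0,b])$ is integrable, so dominated convergence gives
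\begin{equation}
\lim_{\hat g\to\infty}\mathcal N_b=\E\int_{B([0,b])}dx\;\one\{\sigma_x<\delta\}\,F(B^{(\sigma_x)}).
\end{equation}

Now reverse time by setting $B'_t=B_b-B_{b-t}$ and $y=B_b-x$. Then $b-\sigma_x$ is the first visit of $B'$ to $y$. For all but countably many $y>0$ it equals the passage time $T_y$ of $B'$, and $B^{(\sigma_x)}_s=y-B'_{T_y-s}$. The levels $y<0$ are treated by reflection. Hence
\begin{equation}
\lim_{\hat g\to\infty}\mathcal N_b=J_{b,\delta}(F)+J_{b,\delta}(F^-),
\end{equation}
with $\tau=T_y$ in (\ref{eq:J}). Insert this in (\ref{eq:sandwich}), divide by $\delta$, and let $\delta\to0$. By Lemma~\ref{lem:reversal} the upper and lower bounds have the same limit, which is (\ref{eq:goal}). The choice $F=1$ gives (\ref{eq:Z}), and dividing by it gives the limit law. Theorem~\ref{thm} is proved.

\section{Conclusion}

The agreement between an absorbing wall, a discrete chain and a $\delta$--potential does not depend on independent steps. For every $H$ the three models have the same scaling limit, and Eq.~(\ref{eq:meander}) expresses it through an unconditioned chain. The depletion exponent $(1-H)/H$ and the amplitude $2H\,\E M$ are both inherited from the maximum of that free chain.

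The solution has two limitations. For $H\ne1/2$ it reduces the problem to the law of the maximum, but does not give $p$, $\E M$ or $C_H$ in closed form. Also, a correlated Gaussian chain is not a self--avoiding one, even if $H$ is chosen to match its size exponent. Our argument uses a convex energy and the fact that every segment of the free chain is distributed as a shorter free chain. Excluded volume destroys both properties, so the relation $\gamma_1=H$ should not be expected to hold for real polymers in a good solvent.

\end{document}
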